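\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathpazo}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ques}[theorem]{Open Question}

\newcommand{\ted}{\Delta_{\textnormal{\textsf{tree}}}}
\newcommand{\inn}{\textnormal{\textsf{int}}}
\newcommand{\lf}{\textnormal{\textsf{leaf}}}
\newcommand{\spn}{\textnormal{\textsf{span}}}
\newcommand{\chk}{\textnormal{\textsf{check}}}
\newcommand{\offer}{\textnormal{\textsf{offer}}}
\newcommand{\stage}{\textnormal{\textsf{Stage}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wrap}[1]{\langle #1\rangle}

\title{Unit-Cost Tree Edit Distance is as Hard as Clique Detection,\\ Even Without Labels}
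\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{edit distance} between two rooted ordered trees is the least number of node insertions, deletions and relabelings that turn one into the other. For trees with $N$ nodes it can be computed in time $O(N^3)$ by dynamic programming, and in time $\widetilde O(N^{(3+\omega)/2})$ using fast matrix multiplication.

Conditional lower bounds above $N^2$ have been known only when the operations carry large weights. For unit costs, it has been open whether trees are any harder than strings.

We reduce the detection of a $3k$-clique in an $n$-vertex graph to the unit-cost edit distance of two trees with $O(n^{k+2})$ nodes. The trees are \emph{unlabeled}, and one of them has height six. Under the standard hypotheses on clique detection, the problem therefore needs time $N^{\omega-o(1)}$, and combinatorial algorithms need time $N^{3-o(1)}$. The latter bound is tight.

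The reduction shares a feature with Bhattacharya et al.'s embedding of the Hamming metric into the edit metric: data bits are placed in frozen frames that can only be aligned vertically. Nesting such frames lets two trees simulate a nondeterministic \emph{counter program}, whose runs can cross without meeting.

Two further tight bounds for combinatorial algorithms follow. One gives the dependence on the height of the trees. The other shows that a single update in the dynamic problem costs essentially as much as recomputation.
\end{abstract}

\section{Introduction}

Tree edit distance~\cite{Tai79} is the standard way to compare hierarchical data, such as RNA secondary structures, parse trees and XML documents. Its inputs are rooted trees in which the children of each node are ordered. One may relabel a node, delete a node and put its children in its place, or undo such a deletion. Throughout this paper every operation costs one, and $\ted(X,Y)$ is the cost of the cheapest way to turn $X$ into $Y$.

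Strings are the special case of paths, and their complexity is understood. Quadratic time suffices, and it is essentially necessary under the Strong Exponential Time Hypothesis~\cite{BI15,BK15}. For trees with $N$ nodes, a long line of dynamic programs~\cite{Tai79,ZS89,Klein98} ended in the $O(N^3)$ algorithm of Demaine, Mozes, Rossman and Weimann~\cite{DMRW09}. Mao~\cite{Mao21} broke the cubic barrier with fast matrix multiplication. After an improvement by D\"urr~\cite{Durr23}, Nogler et al.~\cite{NPSVXY25} reached $\widetilde O(N^{(3+\omega)/2})$, where $\omega$ is the exponent of matrix multiplication.

\subsection{Looking for a Super-Quadratic Lower Bound}

Bringmann, Gawrychowski, Mozes and Weimann~\cite{BGMW20} showed that tree edit distance with arbitrary operation costs is as hard as all-pairs shortest paths. Their reductions depend on large weights and leave the unit-cost problem open. There, the best lower bound we know of is the quadratic one inherited from strings. Hu, Nogler and Saha~\cite{HNS25} separated trees from strings in the \emph{dynamic} setting, and noted that the static question remained unresolved:

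\begin{center}
\emph{Is unit-cost edit distance harder to compute on trees than on strings?}
\end{center}

We answer this question with a reduction from clique detection. A tree is \emph{unlabeled} if all its nodes have the same label.

\begin{theorem}\label{thm:main}
Fix integers $1\le r\le k$. Given a graph $G$ on $n$ vertices, one can compute in time $O(n^{k+2})$ two unlabeled trees $X,Y$ and an integer $\tau$ such that the following hold.
\begin{enumerate}
\item Both trees have $O(n^{k+2})$ nodes. The height of $X$ is at most $6$, and that of $Y$ is $O(n^r)$.
\item We have $\ted(X,Y)\ge\tau$, with equality if and only if $G$ has a clique of size $2k+r$.
\end{enumerate}
\end{theorem}

A clique of constant size $\kappa$ can be found in time $O(n^\kappa)$ by enumeration, and in time $n^{\omega\kappa/3+O(1)}$ by matrix multiplication~\cite{NP85}. Following Abboud, Backurs and Vassilevska Williams~\cite{ABV18}, we use the assumption that these bounds are best possible. The \emph{Clique Hypothesis} says that there is no $\gamma<\omega/3$ such that $\kappa$-cliques can be detected in time $O(n^{\gamma\kappa})$ for all sufficiently large $\kappa$. The \emph{Combinatorial Clique Hypothesis} says the same for combinatorial algorithms and $\gamma<1$. As usual, ``combinatorial'' is an informal term that excludes fast matrix multiplication. Theorem~\ref{thm:main} itself involves no hypothesis and no informal notion.

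\begin{corollary}\label{cor:static}
Let $\varepsilon>0$. Under the Clique Hypothesis, no algorithm computes the edit distance of two $N$-node trees in time $O(N^{\omega-\varepsilon})$. Under the Combinatorial Clique Hypothesis, no combinatorial algorithm does so in time $O(N^{3-\varepsilon})$. Both statements hold for unlabeled trees, one of which has height at most $6$.
\end{corollary}

Thus the exponent of~\cite{DMRW09} is optimal among combinatorial algorithms, and the use of matrix multiplication in~\cite{Mao21,Durr23,NPSVXY25} was necessary. Since the trees are unlabeled, the bounds apply to every alphabet and every relabeling cost.

For general algorithms we do not close the gap between $\omega$ and $(3+\omega)/2$. In particular, our bound for them exceeds $N^2$ only if $\omega>2$.

\subsection{Shallow Trees and Dynamic Trees}

\paragraph{Dependence on the Height.} The algorithm of Zhang and Shasha~\cite{ZS89} runs in time $O(N^2h_Xh_Y)$ on trees of heights $h_X$ and $h_Y$. When $h_X$ is constant, this is optimal for the whole range of $h_Y$.

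\begin{corollary}\label{cor:height}
Let $0<\alpha\le1$ and $\varepsilon>0$. Under the Combinatorial Clique Hypothesis, no combinatorial algorithm computes in time $O(N^{2+\alpha-\varepsilon})$ the edit distance of two unlabeled trees with at most $N$ nodes and heights at most $6$ and $N^\alpha$.
\end{corollary}

\paragraph{Dynamic Algorithms.} Suppose that nodes are inserted and deleted one at a time, and that the distance must be reported after each update. For unit costs, Hu, Nogler and Saha~\cite{HNS25} proved a quadratic lower bound per update, also from clique detection. For combinatorial algorithms we raise this to the cost of starting from scratch.

\begin{theorem}\label{thm:dynamic}
Let $\varepsilon>0$. Under the Combinatorial Clique Hypothesis, no combinatorial algorithm with polynomial preprocessing time maintains the edit distance of two unlabeled trees with at most $N$ nodes in amortized time $O(N^{3-\varepsilon})$ per update.
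\end{theorem}

\subsection{Related Works}

\paragraph{Embedding the Hamming Metric into the Edit Metric.} Our frames resemble a construction of Bhattacharya, Dey, Goldenberg, Habib, Haeupler, Karthik and Kouck\'y~\cite{BDG25}. They write the input bits into the wildcard positions of a fixed pattern, built from synchronization strings~\cite{HS21} and from objects they call misaligners. However the wildcards are filled, leaving the vertical alignment does not pay. Edit distance then compares the inputs coordinate by coordinate, exactly and with constant overhead, so hardness transfers without loss. We borrow their terms \emph{frozen}, \emph{mutable} and \emph{vertical}. We do not use their theorems, because our frames are made of tree structure instead of symbols.

\paragraph{Lower Bounds for Alignment Problems.} Coordinate gadgets, and the use of symbol counts to pin down optimal alignments, are familiar from the quadratic lower bounds for strings~\cite{BI15,ABV15,BK15}. Viewing a $3k$-clique as a triangle of $k$-cliques goes back to Ne\v{s}et\v{r}il and Poljak~\cite{NP85}. It underlies the lower bounds for parsing, RNA folding and Dyck edit distance in~\cite{ABV18}. Encoding a choice by a node on a long spine appears in the weighted reductions of~\cite{BGMW20}. Enumerating part of a clique through updates is a standard device for dynamic problems~\cite{JX22,HNS25}. The new step here is the simulation of counter programs at unit cost.

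\subsection{Organization of Paper}
Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:frames} introduces tight mappings and frames. Section~\ref{sec:programs} defines counter programs and turns them into trees, and Section~\ref{sec:analysis} analyzes those trees. Section~\ref{sec:clique} gives a program for clique detection and proves Theorem~\ref{thm:main}. Section~\ref{sec:consequences} derives the remaining results.

\section{Proof Overview}\label{sec:overview}

\subsection{Forcing Vertical Alignments Without Weights}

The edit distance of two unlabeled trees is determined by the size of their largest common subforest. Such a forest has no more internal nodes than $X$, and no more leaves than $Y$. We only ask whether both bounds can be met at once. If so, every internal node of $X$ and every leaf of $Y$ must be matched. The leaves of $X$ and the internal nodes of $Y$ remain optional. This gives us hard constraints and free choices in both trees, with no need for weights.

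We encode a bit vector by a row of frozen leaves under a short frozen chain. Each bit is a mutable node, present or absent, above one leaf. A chain of this kind in $X$ can only be matched to a chain of the same kind in $Y$. Since no leaf of $Y$ may be skipped, the two rows are then aligned vertically, and the match is possible only if $x\le y$ in every coordinate. Unlike the frames of~\cite{BDG25}, ours are all identical. A frame of $X$ can therefore be tested against \emph{any} frame of $Y$.

\subsection{Runs that Cross Without Meeting}

The tree $X$ is essentially a row of blocks, and $Y$ is a row of frames that we call atoms. Each block must consume a subtree of $Y$. If two or three atoms have a common parent, they can be consumed together by one block, or separately by several. Think of the number of surplus blocks spent so far as a counter. A group of three atoms then offers to add $2$ to the counter, and the frame tests decide for which counter values the offer is available.

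A run that accepts this offer overtakes a run that is one ahead and declines it. The two never hold the same value between instructions, so they cannot exchange their continuations. Alignments of strings do not behave this way. They are paths in a planar grid, where crossing paths share a vertex.

We use residues modulo $3$ to distinguish \emph{moving} runs from \emph{parked} ones. A moving run advances at a fixed speed and passes the parked runs. Its starting point $v$ can thus be read off from its current position. It may park at $v'$ only if the pair $(v,v')$ passes a test. This performs one step in a graph whose nodes are $k$-cliques of $G$.

\subsection{Closing the Triangle}

Three steps give a walk of length three, which must end where it began. We put the program inside a nested family of windows of $Y$. One node of $X$ has to choose one window, and this single choice fixes both the initial and the final counter value. For strings, such a choice would add no difficulty: one string can be compared with all substrings of another in near-quadratic time~\cite{Schmidt98}. With crossing runs, it expresses triangle detection.

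Finally, a counter value encodes $k$ vertices by its residues modulo $k$ primes of size $O(n)$. Each adjacency test involves at most two primes, so frames of length $O(n^2)$ suffice.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Trees.} From now on, all trees are rooted, ordered and unlabeled. A forest is a sequence of trees, and juxtaposition denotes concatenation. We write $\bullet$ for a single node and $\bullet^m$ for $m$ such nodes side by side. For a nonempty forest $F$, the tree $\wrap{F}$ has a new root whose children are the roots of $F$. We set $\wrap{F}_0=F$ and $\wrap{F}_{h+1}=\wrap{\wrap{F}_h}$.

We write $|X|$, $\inn(X)$ and $\lf(X)$ for the numbers of nodes, internal nodes and leaves of $X$. Height is counted in edges. The \emph{span} of a node $u$, written $\spn(u)$, is the set of leaves in its subtree. It is an interval in the left-to-right order of the leaves. For bit vectors, $x\le y$ is meant coordinatewise.

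\paragraph{Mappings.} A \emph{mapping} between $X$ and $Y$ is a bijection between a set of nodes of $X$ and a set of nodes of $Y$ that preserves, in both directions, the ancestor relation and the left-to-right order of incomparable nodes. We view it as a set $M$ of pairs. Tai's characterization of edit distance~\cite{Tai79} says, for unlabeled trees, that
\begin{equation}\label{eq:tai}
\ted(X,Y)=|X|+|Y|-2\max_M|M|.
\end{equation}
The edit sequences we construct never delete a root, so it does not matter whether that is allowed.

\paragraph{Model.} Running times refer to a word RAM with logarithmic word size. Hidden constants may depend on $k$. Graphs have no loops.

\section{Tight Mappings and Frames}\label{sec:frames}

Define
\[
\tau(X,Y):=|X|+|Y|-2\bigl(\inn(X)+\lf(Y)\bigr).
\]
Call a mapping \emph{tight} if it has $\inn(X)+\lf(Y)$ pairs.

\begin{lemma}\label{lem:tight}
We have $\ted(X,Y)\ge\tau(X,Y)$, with equality if and only if a tight mapping exists. A tight mapping yields a strictly increasing map $\lambda$ from the leaves of $Y$ to the leaves of $X$, and an injection $\mu$ from the internal nodes of $X$ to the internal nodes of $Y$, such that
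\begin{equation}\label{eq:span}
\spn(\mu(u))=\lambda^{-1}(\spn(u))\qquad\text{for every internal node $u$ of $X$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be a mapping. Call a pair of $M$ \emph{terminal} if its nodes have no matched proper descendants. This holds for one node of the pair exactly when it holds for the other. Both nodes of a non-terminal pair are internal, so there are at most $\inn(X)$ non-terminal pairs. The $Y$-nodes of the terminal pairs are pairwise incomparable. Their spans are therefore disjoint, and there are at most $\lf(Y)$ terminal pairs. Together with~\eqref{eq:tai}, this proves the first statement.

Now let $M$ be tight, so that both bounds are attained. Every internal node $u$ of $X$ then lies in a non-terminal pair, and we let $\mu(u)$ be its partner. Consequently the $X$-node of each terminal pair is a leaf. The spans of the terminal $Y$-nodes are $\lf(Y)$ disjoint nonempty sets, so each is a single leaf and together they cover all leaves. For a leaf $\ell$ of $Y$, let $w_\ell$ be the terminal $Y$-node with span $\{\ell\}$, and let $\lambda(\ell)$ be its partner. Since $M$ preserves the left-to-right order, $\lambda$ is strictly increasing.

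Since $M$ preserves ancestry, $\lambda(\ell)\in\spn(u)$ if and only if $w_\ell$ is a proper descendant of $\mu(u)$. The latter clearly implies $\ell\in\spn(\mu(u))$. Conversely, suppose $\ell\in\spn(\mu(u))$. Then $w_\ell$ and $\mu(u)$ are comparable. As $w_\ell$ is terminal and $\mu(u)$ is matched and non-terminal, $w_\ell$ must be the lower of the two. This proves~\eqref{eq:span}.
\end{proof}

Fix an integer $L\ge2$.

\begin{defi}[Frames]
For $z\in\{0,1\}^L$ and $h\ge1$, let
\[
F_h(z):=\bigl\langle\,\wrap{\bullet}_{z_1}\,\wrap{\bullet}_{z_2}\cdots\wrap{\bullet}_{z_L}\,\bigr\rangle_h .
\]
Its $L$ leaves and its $h$ top nodes are \emph{frozen}. The other nodes, one for each $z_i=1$, are \emph{mutable}. A subtree of $Y$ of the form $F_3(y)$ is an \emph{atom}, with \emph{vector} $y$. We call $Y$ \emph{framed} if every set of at most $L$ leaves that is the span of two distinct internal nodes is the leaf set of an atom.
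\end{defi}

The next lemma plays the role of the misaligner guarantee in~\cite{BDG25}. Whatever the mutable nodes are, a frame can only be aligned with a whole frame, and only vertically.

\begin{lemma}[Vertical Alignment]\label{lem:vertical}
Let $Y$ be framed, and let $\lambda,\mu$ come from a tight mapping. If $F_2(x)$ is a subtree of $X$, then the preimage of its leaves under $\lambda$ is the leaf set of an atom whose vector $y$ satisfies $x\le y$.
\end{lemma}

\begin{proof}
The two top nodes of $F_2(x)$ have the same span, of size $L$. By~\eqref{eq:span}, their images under $\mu$ are two distinct internal nodes with a common span $I$. Since $\lambda$ is injective, $|I|\le L$. Hence $I$ is the leaf set of an atom $F_3(y)$, and $|I|=L$. As $\lambda$ is increasing, it sends the $i$-th leaf of the atom to the $i$-th leaf of $F_2(x)$.

Suppose $x_i=1$. Apply~\eqref{eq:span} to the corresponding mutable node of $F_2(x)$. It shows that the $i$-th leaf of the atom is, by itself, the span of an internal node of $Y$. Since $L\ge2$, that node is a mutable node of the atom, so $y_i=1$.
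\end{proof}

\section{Embedding Counter Programs into Trees}\label{sec:programs}

Fix positive integers $q_1,\dots,q_g$, called the \emph{moduli}, and let $L:=q_1+\dots+q_g\ge2$.

\begin{defi}[Local Sets]
A set $S\subseteq\Z$ is \emph{local} if there are sets $S_i\subseteq\Z/q_i\Z$ such that
\[
S=\{d\in\Z: (d\bmod q_i)\in S_i\text{ for all }i\}.
\]
A local set always comes with such a description. We write $y(S)\in\{0,1\}^L$ for the concatenation of the indicator vectors of $S_1,\dots,S_g$. For $t\in\Z$, we write $x(t)\in\{0,1\}^L$ for the concatenation of the indicator vectors of the singletons $\{t\bmod q_i\}$.
\end{defi}

A translate $S+j$ of a local set is local, and its description is obtained by rotating each $S_i$. By definition,
\begin{equation}\label{eq:test}
x(t)\le y(S)\iff t\in S.
\end{equation}

\begin{defi}[Counter Programs]
A \emph{counter program} is a finite sequence of instructions acting on an integer counter $d$. There are two kinds, in which $S$ is a local set and $\delta\in\{1,2\}$.
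\begin{enumerate}
\item $\chk(S)$: the execution fails unless $d\in S$.
\item $\offer(\delta,S)$: if $d\in S$, the execution may \emph{accept} and add $\delta$ to $d$. It may always \emph{decline} and leave $d$ unchanged.
\end{enumerate}
A \emph{run} is an execution of all the instructions, in order, that does not fail.
\end{defi}

Let $\Pi$ be a counter program with $m\ge4$ instructions, and let $A\ge1$ and $D\ge0$ be integers. We build two trees from these data.

\paragraph{The Tree $Y$.} Let $E:=F_3(1^L)$, an atom that passes every test. The $j$-th instruction, for $j=1,\dots,m$, becomes the tree
\[
C_j:=\begin{cases}
F_3(y(S+j)) & \text{for }\chk(S),\\[2pt]
\bigl\langle E\;\,F_3(y(S+j+1))\bigr\rangle & \text{for }\offer(1,S),\\[2pt]
\bigl\langle E\;\,F_3(y(S+j+1))\;\,E\bigr\rangle & \text{for }\offer(2,S).
\end{cases}
\]
We then set
\[
W_0:=\wrap{C_1C_2\cdots C_m},\qquad W_a:=\wrap{EEE\;W_{a-1}\;EEE}\quad(1\le a<A),\qquad Y:=\wrap{W_{A-1}}.
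\]

\paragraph{The Tree $X$.} Let $T:=m+D$. For $t=1,\dots,T$, the $t$-th \emph{block} is
\[
B_t:=\bigl\langle F_2(x(t))\;\bullet^{2L}\bigr\rangle .
\]
The \emph{body} is $B:=\wrap{B_1B_2\cdots B_T}$, and
\[
X:=\bigl\langle\bullet^{3AL}\;B\;\bullet^{3AL}\bigr\rangle .
\]

Both trees have $O((m+A+D)L)$ nodes and can be written down in that much time. The height of $X$ is at most $6$, and the height of $Y$ is at most $A+6$.

\begin{theorem}\label{thm:embed}
For these trees, $\ted(X,Y)=\tau(X,Y)$ if and only if there is an $a\in\{0,\dots,A-1\}$ such that $\Pi$ has a run from $3a$ to $D-3a$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:embed}}\label{sec:analysis}

We begin by listing the spans of the internal nodes of $Y$.
\begin{itemize}
\item A mutable node spans one leaf, and no other internal node has that span.
\item The three top nodes of an atom span its $L$ leaves.
\item The root of a tree $C_j$ that comes from an offer spans $2L$ or $3L$ leaves.
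\item The root of $W_a$ spans at least $mL\ge4L$ leaves. The root of $Y$ has the same span as the root of $W_{A-1}$.
\end{itemize}
In particular, $Y$ is framed. We call the spans of the second and third kinds \emph{short windows}. A short window consists of the leaves of one, two or three consecutive atoms.

A \emph{tiling} of $W_a$ is a partition of its leaves into short windows $I_1,\dots,I_T$, listed from left to right, such that for each $t$ the vector $y$ of the first atom of $I_t$ satisfies $x(t)\le y$. Note that the number of windows must be exactly $T$. The theorem follows from Lemma~\ref{lem:tight} and the three claims below.

\begin{claim}
If there is a tight mapping between $X$ and $Y$, then some $W_a$ has a tiling.
\end{claim}

\begin{proof}
Take $\lambda$ and $\mu$ from Lemma~\ref{lem:tight}, and let $I_t$ be the preimage under $\lambda$ of the leaves of $B_t$. By~\eqref{eq:span}, $I_t$ is the span of an internal node of $Y$. It has at most $3L$ leaves, because $B_t$ has $3L$ leaves.

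The first $L$ leaves of $B_t$ are those of $F_2(x(t))$. By Lemma~\ref{lem:vertical} and the monotonicity of $\lambda$, the interval $I_t$ begins with the leaves of an atom whose vector $y$ satisfies $x(t)\le y$. Hence $L\le|I_t|\le3L$, and the list above shows that $I_t$ is a short window.

The sets $I_1,\dots,I_T$ are disjoint and appear from left to right. Their union is the preimage of the leaves of $B$, so by~\eqref{eq:span} it is also the span of an internal node. It has at least $TL\ge4L$ leaves, so it is the leaf set of some $W_a$.
\end{proof}

\begin{claim}
If some $W_a$ has a tiling, then $\ted(X,Y)\le\tau(X,Y)$.
\end{claim}

\begin{proof}
Let $I_1,\dots,I_T$ be the tiling. Let $b:=3(A-1-a)L$ be the number of leaves of $Y$ on each side of $W_a$. Define
\[
Z_t:=\bigl\langle F_2(x(t))\;\bullet^{|I_t|-L}\bigr\rangle,\qquad
Z:=\bigl\langle\bullet^{b}\;\wrap{Z_1\cdots Z_T}\;\bullet^{b}\bigr\rangle .
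\]
Since $|I_t|-L\le2L$ and $b\le3AL$, we obtain $Z$ from $X$ by deleting only leaves. No internal node becomes a leaf in the process, so $\inn(Z)=\inn(X)$.

We also obtain $Z$ from $Y$. Keep all leaves, the root of $Y$, and the root of $W_a$. For each $t$, keep in addition:
\begin{itemize}
\item the highest node whose span is $I_t$;
\item the lower two of the three top nodes of the first atom of $I_t$;
\item the mutable nodes of that atom at the positions where $x(t)$ is $1$. These exist by the definition of a tiling.
\end{itemize}
Delete all other nodes. The nodes kept for $I_t$, together with its leaves, form $Z_t$. The result is therefore $Z$, and $\lf(Z)=\lf(Y)$.

Thus $|Z|=\inn(X)+\lf(Y)$, and $\ted(X,Y)\le(|X|-|Z|)+(|Y|-|Z|)=\tau(X,Y)$.
\end{proof}

\begin{claim}
The tree $W_a$ has a tiling if and only if $\Pi$ has a run from $3a$ to $D-3a$.
\end{claim}

\begin{proof}
The atoms of $W_a$ are, in order, $3a$ copies of $E$, the atoms of $C_1,\dots,C_m$, and $3a$ further copies of $E$. Consider a partition of its leaves into short windows. Each of the $6a$ outer atoms, and each atom coming from a check, must be a window by itself. The $\delta+1$ atoms of an instruction $\offer(\delta,S)$ form either one window or $\delta+1$ windows. Call the first option declining and the second accepting. In this way, partitions correspond bijectively to choices of which offers to accept.

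Fix such a choice. Let $d_j$ be $3a$ plus the sum of the increments accepted before instruction $j$, for $1\le j\le m+1$. The first window of $C_j$ has index $j+d_j$. By~\eqref{eq:test}, the conditions on the first atoms of the windows are as follows.
\begin{itemize}
\item For $\chk(S)$, we need $j+d_j\in S+j$. That is, $d_j\in S$.
\item For a declined offer, the single window begins with $E$, so there is no condition.
\item For an accepted $\offer(\delta,S)$, only the second atom matters. Its window has index $j+d_j+1$, so we need $j+d_j+1\in S+j+1$. That is, $d_j\in S$.
\end{itemize}
The outer atoms impose no condition. Hence all conditions hold exactly when the choices form a run of $\Pi$ from $3a$ to $d_{m+1}$. The total number of windows is $m+d_{m+1}+3a$. It equals $T$ exactly when $d_{m+1}=D-3a$.
\end{proof}

This completes the proof of Theorem~\ref{thm:embed}.\qed

\section{A Counter Program for Clique Detection}\label{sec:clique}

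Let $G$ have vertex set $V=\{0,\dots,n-1\}$, where $n\ge2$, and fix $1\le r\le k$. By Bertrand's postulate, we can choose primes $p_i$ with $2^{i-1}n<p_i\le2^in$ for $i=1,\dots,k$. They are distinct, and trial division finds them in time $O(n^2)$. Put
\[
P:=p_1\cdots p_k=O(n^k),\qquad A:=p_1\cdots p_r=O(n^r).
\]
The moduli are the $k^2$ numbers $3p_ip_j$ for $1\le i,j\le k$. Hence $L=O(n^2)$.

\subsection{One Step in a Graph}

For $c\in\{0,1,2\}$, let $H_c:=\{d\in\Z:d\equiv c\pmod3\}$. Every union of these sets is local. Let $R\subseteq\Z\times\Z$ be a relation such that, for each $\rho$, the set
\begin{equation}\label{eq:park}
S_\rho:=\{3u: u\in\Z,\ (u-\rho+1,\;u+1)\in R\}
\end{equation}
is local. The program $\stage(R)$ has $2P$ rounds. Round $\rho=1,\dots,2P$ is
\[
\offer(1,S_\rho);\quad\offer(2,H_0);\quad\chk(H_1\cup H_2);\quad\offer(1,H_2);\quad\chk(H_0\cup H_1).
\]
After the last round come the three instructions
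\[
\chk(H_1);\quad\offer(2,H_1);\quad\chk(H_0).
\]

\begin{lemma}\label{lem:stage}
Let $v\in\Z$. The final values of the runs of $\stage(R)$ that start at $3v$ are exactly the numbers $3v'$ with $1\le v'-v\le2P$ and $(v,v')\in R$.
\end{lemma}

\begin{proof}
A counter in $H_1$ cannot accept any offer of a round, and it passes both checks. Once it enters $H_1$, it therefore stays fixed until all rounds are over. We call such a counter \emph{parked}.

Suppose that a round begins with counter $3u$. If the run accepts the first offer, the counter is parked at $3u+1$. If it declines, it must accept the second offer to pass the first check. It must then accept the third offer to pass the second check. These offers are available, and the round ends with counter $3(u+1)$.

By induction, a run that has not yet parked begins round $\rho$ with $u=v+\rho-1$. By~\eqref{eq:park}, it may park in that round if and only if $(v,v+\rho)\in R$. The instruction $\chk(H_1)$ eliminates the runs that never park. The last two instructions force the others to add $2$. A run that parked in round $\rho$ thus ends at $3(v+\rho-1)+1+2=3(v+\rho)$.
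\end{proof}

\subsection{Three Steps and a Triangle}

To an integer $v$ we associate four lists of residues, each residue modulo $p_i$ being taken in $\{0,\dots,p_i-1\}$:
\[
\Lambda_0(v):=(v\bmod p_i)_{i\le r},\qquad
\Lambda_1(v)=\Lambda_2(v):=(v\bmod p_i)_{i\le k},\qquad
\Lambda_3(v):=((-v)\bmod p_i)_{i\le r}.
\]
For $s\in\{1,2,3\}$, let $(v,v')\in R_s$ if the entries in every two distinct positions of the concatenated list $\Lambda_{s-1}(v)\Lambda_s(v')$ are adjacent vertices of $G$. For a set $U\subseteq V$, let
\[
Q_s(U):=\{3v: v\in\Z,\text{ every entry of }\Lambda_s(v)\text{ lies in }U\}.
\]
For Theorem~\ref{thm:main} we only need $U=V$. Other sets $U$ are used for Theorem~\ref{thm:dynamic}.

\begin{obs}
The sets $Q_s(U)$ are local, and so are the sets~\eqref{eq:park} for $R=R_s$. Given the adjacency matrix of $G$, each of their descriptions can be computed in time $O(L)$.
\end{obs}

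\begin{proof}
The residue of $d$ modulo $3p_ip_j$ determines whether $d=3u$ for an integer $u$. If so, it also determines $u$ modulo $p_i$ and modulo $p_j$. For fixed $\rho$, each set in question is defined by $3\mid d$ and by $O(k^2)$ conditions, each depending only on $u\bmod p_i$ and $u\bmod p_j$ for some $i,j$. Assign each condition to the modulus $3p_ip_j$, and test every residue.
\end{proof}

Let $\Pi(U)$ be the program
\[
\stage(R_1);\ \chk(Q_1(U));\ \stage(R_2);\ \chk(Q_2(U));\ \stage(R_3);\ \chk(Q_3(U)).
\]
It has $m=3(10P+4)$ instructions. Put $D:=12P$.

\begin{lemma}\label{lem:clique}
The induced subgraph $G[U]$ has a clique of size $2k+r$ if and only if there is an $a\in\{0,\dots,A-1\}$ such that $\Pi(U)$ has a run from $3a$ to $D-3a$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:stage}, such a run exists if and only if there are integers $v_0=a$, $v_1$, $v_2$ and $v_3=4P-a$ with
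\begin{equation}\label{eq:walk}
1\le v_s-v_{s-1}\le2P,\qquad(v_{s-1},v_s)\in R_s,\qquad3v_s\in Q_s(U)\qquad(s=1,2,3).
\end{equation}
Every $p_i$ divides $P$, so $\Lambda_3(4P-a)=\Lambda_0(a)$.

Suppose that~\eqref{eq:walk} holds. The three lists $\Lambda_0(a)$, $\Lambda_1(v_1)$ and $\Lambda_2(v_2)$ have $2k+r$ entries in total, all in $U$. Any two of these entries are compared by one of $R_1,R_2,R_3$, so they are adjacent. Since $G$ has no loops, the entries are distinct and form a clique.

Conversely, split a clique of size $2k+r$ in $G[U]$ into lists of lengths $r$, $k$ and $k$. Each $p_i$ exceeds $n$. By the Chinese remainder theorem, these lists equal $\Lambda_0(a)$, $\Lambda_1(b)$ and $\Lambda_2(c)$ for some $0\le a<A\le P$ and $0\le b,c<P$. Take $v_1:=P+b$ and $v_2:=2P+c$, which have the same lists as $b$ and $c$. The three differences in~\eqref{eq:walk} are
\[
P+b-a,\qquad P+c-b,\qquad2P-a-c,
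\]
and each lies between $1$ and $2P$. The other conditions hold because the lists form a clique in $G[U]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply the construction of Section~\ref{sec:programs} to $\Pi(V)$, $A$ and $D$, and let $\tau:=\tau(X,Y)$. The size of the trees and the construction time are $O((m+A+D)L)=O(n^{k+2})$. The heights are at most $6$ and $A+6=O(n^r)$. Lemma~\ref{lem:tight} gives $\ted(X,Y)\ge\tau$. By Theorem~\ref{thm:embed} and Lemma~\ref{lem:clique}, equality holds exactly when $G$ has a clique of size $2k+r$.
\end{proof}

\section{Consequences for Static and Dynamic Algorithms}\label{sec:consequences}

We may assume $\varepsilon\le1$ throughout. The following observation absorbs additive constants in the exponents.

\begin{obs}\label{obs:pad}
Let $\gamma>0$ and $C$ be constants. Suppose that $\kappa$-cliques can be detected in time $O(n^{\gamma\kappa+C})$ for all $\kappa$ in an infinite set of positive integers with bounded gaps. Then, for every $\gamma'>\gamma$, they can be detected in time $O(n^{\gamma'\kappa})$ for all sufficiently large $\kappa$.
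\end{obs}

\begin{proof}
Adding a vertex adjacent to all others raises the clique number by exactly one. A bounded number of such additions reaches a clique size in the given set. The running time is then $O(n^{\gamma\kappa+O(1)})$, where the additive constant does not depend on $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:static}]
Suppose that the problem can be solved in time $O(N^c)$, where $c\ge1$. Theorem~\ref{thm:main} with $r=k$ then detects cliques of size $\kappa=3k$ in time $O(n^{c(k+2)})=O(n^{c\kappa/3+2c})$. By Observation~\ref{obs:pad}, this contradicts the Clique Hypothesis if $c<\omega$. The reduction only writes down the two trees. So if the algorithm is combinatorial and $c<3$, it contradicts the Combinatorial Clique Hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:height}]
For $k\ge1/\alpha$, take $r:=\lfloor\alpha k\rfloor$, and let $N=\Theta(n^{k+2})$ bound the sizes of the trees in Theorem~\ref{thm:main}. For large $n$, the height of $Y$ is $O(n^r)\le N^\alpha$. The assumed algorithm detects cliques of size $\kappa=2k+r\ge(2+\alpha)k-1$ in time $O(n^{(k+2)(2+\alpha-\varepsilon)})$. The exponent is at most $\gamma\kappa+7$, where $\gamma=(2+\alpha-\varepsilon)/(2+\alpha)<1$. Now apply Observation~\ref{obs:pad}.
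\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
Suppose that preprocessing takes time $O(N^c)$ for an integer $c\ge1$. We detect cliques of size $\kappa=(c+3)k$. Take $r=k$, build the trees for $\Pi(V)$, and preprocess them.

Enumerate all cliques of size $ck$ in $G$. For each one, let $U$ be the set of its common neighbors, and change the trees into those for $\Pi(U)$. Only three check instructions depend on $U$. The change therefore consists of at most $3L$ insertions and deletions of mutable nodes in three atoms of $Y$. We keep track of $\tau(X,Y)$ as we go. By Theorem~\ref{thm:embed} and Lemma~\ref{lem:clique}, the reported distance equals $\tau(X,Y)$ exactly when $G[U]$ has a clique of size $3k$. This happens for some $U$ if and only if $G$ has a clique of size $\kappa$.

The trees have at most $N=O(n^{k+2})$ nodes at all times. The total time is
\[
O\bigl(n^{c(k+2)}+n^{ck}\cdot n^2\cdot n^{(3-\varepsilon)(k+2)}\bigr)=O\bigl(n^{(c+3-\varepsilon)k+2c+8}\bigr).
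\]
Observation~\ref{obs:pad} with $\gamma=(c+3-\varepsilon)/(c+3)<1$ gives the contradiction.
\end{proof}

Our reduction only asks whether one counting bound is attained. In this sense it simulates Boolean matrix products, whereas the algorithm of~\cite{NPSVXY25} computes monotone min-plus products. Whether the problem is hard enough to need the latter is the main question we leave.

\begin{ques}
Does unit-cost tree edit distance require time $N^{2+\Omega(1)}$ under a standard hypothesis even if $\omega=2$?
\end{ques}

\end{document}
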